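# Adaptive Poisson Perturbations Give Oracle-Efficient Square-Root Regret for Contextual Bandits With Adversarial Losses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an oracle-efficient algorithm with nearly optimal regret for contextual bandits with i.i.d. contexts and adversarial losses. The learner can sample the context distribution, and it reaches the policy class $\Pi$ only through a cost-sensitive classification oracle. With $A$ actions and $T$ rounds, the regret is $\tilde O(\sqrt{AT\log|\Pi|})$ with high probability, using at most $3A$ oracle calls per round in expectation. The best earlier bound known to us grows as $T^{2/3}$. The result extends to smoothed contexts and to infinite policy classes of finite Natarajan dimension.

## 1 Introduction

In a contextual bandit problem, a learner repeatedly sees a context, takes an action, and observes the loss of that action alone. It competes with a class of policies that is usually far too large to list. The model covers recommendation, advertising and treatment assignment, where losses may drift in ways that no fixed distribution describes.

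An instance consists of a context space $\mathcal X$, a distribution $\mathcal D$ on $\mathcal X$, a set $\mathcal A$ of $A\ge2$ actions, and a class $\Pi$ of maps from $\mathcal X$ to $\mathcal A$. Each round $t=1,\dots,T$ runs as follows.

- An adversary picks a joint law for a context $x_t$ and a loss vector $\ell_t\in[0,1]^{\mathcal A}$. It may use everything that happened in earlier rounds, including the learner's random choices. The marginal law of $x_t$ must have density at most $1/\sigma$ with respect to $\mathcal D$, for a known $\sigma\in(0,1]$.
- The pair $(x_t,\ell_t)$ is drawn. The learner sees $x_t$, chooses $a_t$, and observes $\ell_t(a_t)$.

The main case is $\sigma=1$, in which the contexts are i.i.d. from $\mathcal D$. The regret is
$$\mathrm{Reg}=\sum_{t=1}^T\ell_t(a_t)-\min_{\pi\in\Pi}\sum_{t=1}^T\ell_t(\pi(x_t)).$$

As in [19, 23, 5], the learner may draw unlabeled contexts from $\mathcal D$. It may also call an *optimization oracle*, which takes a finite list of contexts with costs for the actions and returns a cheapest policy in $\Pi$. Returned policies can be stored and evaluated. An algorithm is *oracle-efficient* if it runs in time polynomial in $A$, $T$, $1/\sigma$ and $\log|\Pi|$ when these operations have unit cost.

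Exponential weights achieve regret $O(\sqrt{AT\log|\Pi|})$, but they keep one number per policy [4]. Oracle-efficient methods reach this rate when the losses are also i.i.d. [9, 3]. With adversarial losses, their rate has stood at $T^{2/3}$ since 2016 [23, 5]. That work leaves the following question open:

> *Can an oracle-efficient learner achieve $\sqrt T$ regret when the contexts are i.i.d. and the losses are adversarial?*

We show that it can.

### 1.1 Our Approach and Technical Novelties

We start from the idea behind Wang's randomized linear programming method for Markov decision problems [24]. That method samples from its current iterate and reweights each sample by the inverse of its probability. The resulting noise has unbounded variance. Wang controls it by giving every increment the same sign. Then $e^{-y}\le1-y+y^2/2$ applies to increments of any size, and the variance enters only through its average under the current iterate, where the inverse probabilities cancel [24, Lemmas 2 and 4]. The same cancellation underlies the bandit algorithms of [4].

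These arguments use explicit multiplicative updates, which an oracle does not provide. We recover the cancellation for a method that only solves perturbed optimization problems.

1. **The perturbation has one sign.** We add to the observed data a Poisson number of artificial importance-weighted *losses* on fresh contexts. Every policy receives the same artificial loss on average. The oracle can profit only from downward fluctuations, and these are sub-Gaussian however large the weights are.

2. **The variance is averaged under the current policy.** By the Mecke formula, inserting one real observation has the effect of one of the artificial observations already present. This bounds the instability of the oracle by a variance averaged over the oracle's own output (Lemma 1).

3. **The perturbation follows the importance weights.** At each context and action, we add noise at the weight scale currently in use there. The cost of adding it is again averaged under the current policy. The resulting variances telescope into logarithms.

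4. **Action probabilities are never computed.** Waiting times supply the weights of the real observations. Occasional batches of stored policies supply those of the artificial ones.

### 1.2 Main Results

1. For i.i.d. contexts, with probability at least $1-\delta$,
$$\mathrm{Reg}=O\Big(\sqrt{AT\log|\Pi|}\;\log^{3/2}(T/\delta)\Big).$$
The algorithm makes at most $3A$ oracle calls per round in expectation. The regret is optimal up to logarithmic factors, even among algorithms with unlimited computation.

2. For smoothed contexts, the bound holds with $T/\sigma$ in place of $T$ under the square root. The bound on oracle calls is unchanged.

3. For i.i.d. contexts and a countable class of Natarajan dimension $d_0$, the regret is $O(\sqrt{ATd_0}\,\log^2(T/\delta))$.

**Notations.** Logarithms are natural unless a base is shown. We write $\mathbf E_x$ for expectation over $x\sim\mathcal D$, and $\mathbf E_t$ for expectation given everything before the draw of $(x_t,\ell_t)$. The least power of two that is at least $k$ is $\lceil k\rceil_2$, and $y_+=\max\{y,0\}$. Except in Theorem 2, $\Pi$ is finite and $d\ge\max\{1,\log|\Pi|\}$ is a known number. All maps are assumed measurable.

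## 2 Related Literatures

For i.i.d. contexts and losses, Dudík et al. [9] and Agarwal et al. [3] obtained nearly optimal regret with an optimization oracle. Hazan and Koren [11] showed that such an oracle does not suffice for efficient online learning against an unrestricted adversary. This motivates restricting the contexts while leaving the losses free.

Rakhlin and Sridharan [19] gave the first oracle-efficient algorithm for our setting, with regret of order $T^{3/4}$. Syrgkanis, Krishnamurthy and Schapire [22] obtained sublinear regret when the contexts are known in advance or the class has a small separator. Syrgkanis, Luo, Krishnamurthy and Schapire [23] lowered the exponent of [19] to $2/3$. Banihashem et al. [5] then improved the dependence on $A$. Wu, Sima and Szpankowski [25] removed the need to sample $\mathcal D$, at a slower rate.

| Method | Losses | Oracle-efficient | Regret |
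|---|---|---|---|
| Exp4 [4] | adversarial | no | $\sqrt{ATd}$ |
| [9, 3] | i.i.d. | yes | $\tilde O(\sqrt{ATd})$ |
| BISTRO [19] | adversarial | yes | $T^{3/4}A^{1/2}d^{1/4}$ |
| [23] | adversarial | yes | $(AT)^{2/3}d^{1/3}$ |
| [5] | adversarial | yes | $T^{2/3}(Ad)^{1/3}$ |
| **Main Result 1** | adversarial | yes | $\tilde O(\sqrt{ATd})$ |
| Lower bound [2] | i.i.d. | any algorithm | $\Omega(\sqrt{ATd/\log A})$ |

*Table 1: Regret with i.i.d. contexts, where $d=\log|\Pi|$ and $T\ge Ad$.*

The methods of [19, 23, 5] fix their perturbation in advance, so it must cover the largest importance weight. With exploration rate $\gamma$, the bound of [5] has the form $\sqrt{ATd/\gamma}+\gamma T$, which gives the exponent $2/3$. Our analysis pays for a large weight only in proportion to the probability of the action that carries it.

Square-root regret has recently been obtained for adversarial tabular and linear Markov decision processes [15, 13, 16]. Those results use the tabular or linear structure. We assume no relation between the losses and the policy class.

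Several of our tools come from earlier work.

- Following the perturbed leader was developed in [12]. Its analysis through a potential appears in [1], and perturbations that accumulate over time appear in [7].
- Perturbing on sampled contexts was used in [19, 6]. The closest antecedent of our perturbation is that of Haghtalab, Han, Shetty and Yang [10], who use a Poisson number of artificial examples for full-information classification.
- Weights obtained from waiting times are the geometric resampling of Neu and Bartók [18]. Shrinking the loss estimates to get a high-probability bound follows Neu [17].
- The selection step in Lemma 1 is of the kind studied by Russo and Zou [20]. The telescoping of the noise resembles that of adaptive gradient methods [8].

What we add is the one-signed perturbation that adapts to the importance weights, and the variance bound that it satisfies.

## 3 Records, Poisson Lists, and the Perturbed Leader

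If $T<Ad/\sigma$, every algorithm has regret at most $T\le\sqrt{ATd/\sigma}$. We therefore assume $T\ge Ad/\sigma$ and set
$$M=\Big\lceil\sqrt{\sigma AT/d}\,\Big\rceil_2,\quad J=1+\log_2M,\quad b=\sqrt{T/\sigma},\quad r=\frac1{\sqrt{\sigma T}},\quad B=\frac{2JAT}{\sigma}.$$
Since $\sqrt{\sigma AT/d}\le M\le2\sqrt{\sigma AT/d}$, these parameters satisfy
$$2\le M\le2T,\qquad r<1,\qquad rb=\frac1\sigma,\qquad rT=b,\qquad \frac{bM}{B}\le\frac1J,\qquad\frac{Ab^2}{B}=\frac1{2J}.\tag{1}$$

Let $\mathcal W=\{1,2,4,\dots,M\}$, a set of size $J$. A *record* is a triple $z=(x,a,w)\in\mathcal X\times\mathcal A\times\mathcal W$. It charges policy $\pi$ the cost
$$z(\pi)=w\,\mathbf 1\{\pi(x)=a\}.$$
A *list* $L$ is a finite multiset of records, and $+$ denotes the union of lists. Put
$$L(\pi)=\sum_{z\in L}z(\pi),\qquad \phi(L)=\min_{\pi\in\Pi}L(\pi).$$
The oracle returns a minimizer $\mathsf O(L)$. It may break ties by any rule that depends only on the multiset $L$.

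Define a measure $m$ on records by
$$\int F\,dm=\mathbf E_x\sum_{a\in\mathcal A}\sum_{w\in\mathcal W}\frac{F(x,a,w)}{w}.$$
A *rate* is a bounded function $n\ge0$ on records. We write $P\sim\mathrm{Poi}(n)$ for a Poisson process with intensity $n\,dm$. It is a random list whose length is Poisson with mean $\int n\,dm$ and whose records are i.i.d. with law proportional to $n\,dm$.

We use four standard facts (see [14]). For finite intensities, each follows by conditioning on the length of the list.

- **(P1)** The union of independent Poisson lists is Poisson, and the rates add. Keeping each record $z$ independently with probability $\theta(z)$ multiplies the rate by $\theta$.
- **(P2)** For bounded $\psi\ge0$, $\ \mathbf E\prod_{z\in P}\psi(z)=\exp\int(\psi-1)\,n\,dm$.
- **(P3)** (Mecke formula.) For $F\ge0$, $\ \mathbf E\sum_{z\in P}F(z,P)=\int\mathbf E[F(z,P+z)]\,n(z)\,m(dz)$.
- **(P4)** For bounded $f\ge0$, the law $\mathrm{Poi}((1+f)n)$ has density $e^{-\int fn\,dm}\prod_{z\in P}(1+f(z))$ with respect to $\mathrm{Poi}(n)$.

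A rate is *balanced* if $\sum_wn(x,a,w)$ equals the same constant $\bar n$ for all $(x,a)$. In that case
$$\mathbf E\,P(\pi)=\mathbf E_x\sum_wn(x,\pi(x),w)=\bar n\qquad\text{for every }\pi .$$
For a list $L$ and a balanced rate $n$, let $Q(L,n)$ be the law of the *perturbed leader* $\mathsf O(L+P)$, where $P\sim\mathrm{Poi}(n)$. Our potential is
$$\Phi(L,n)=\mathbf E\,\phi(L+P)-\bar n .$$

## 4 Algorithms

We first explain how rates are stored and sampled. We then state the learning algorithm and count its oracle calls.

### 4.1 Programming Techniques for Adaptive Perturbations

A *batch* is a sequence $\beta=(\pi_1,\dots,\pi_M)$ of policies. It assigns a weight to every pair $(x,a)$. If $k+1$ is the second index $i$ with $\pi_i(x)=a$, set $w_\beta(x,a)=\lceil k\rceil_2$. If there is no second such index, set $w_\beta(x,a)=M$. The function
$$\kappa_\beta(x,a,w)=\mathbf 1\{w=w_\beta(x,a)\}$$
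is a balanced rate. So is the *initial rate* $n_1(x,a,w)=B/w$.

**Proposition 1.** *Let $n=n_1+b\sum_{i=1}^k\kappa_{\beta_i}$. One can sample from $Q(L,n)$ with one oracle call and, in expectation, at most $2AB+kAb$ contexts from $\mathcal D$. Each context needs at most $M$ policy evaluations.*

*Proof.* For each $(a,w)$, draw a Poisson number of contexts with mean $B/w^2$ and form the records $(x,a,w)$. This produces $\mathrm{Poi}(n_1)$, and $\sum_ww^{-2}\le2$.

For each batch $\beta_i$ and each action $a$, draw a Poisson number of contexts with mean $b$. For each of them compute $w=w_{\beta_i}(x,a)$ and keep $(x,a,w)$ with probability $1/w$. By (P1), the union $P$ of all these records has law $\mathrm{Poi}(n)$. Return $\mathsf O(L+P)$. ∎

The weight assigned by a random batch behaves like an inverse probability.

**Proposition 2.** *Fix $(x,a)$. Let the policies in $\beta$ be i.i.d. with $\mathbf P(\pi_i(x)=a)=p$, and let $q$ be the law of $w_\beta(x,a)$. Then:*

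1. *$q(w)=\sum_{k:\lceil k\rceil_2=w}kp^2(1-p)^{k-1}$ for $w<M$;*
2. *$\sum_wq(w)\,wp\le4$;*
3. *$\sum_wq(w)\,(wp-2-4s)_+\le4e^{-s}$ for every $s\ge0$.*

*Proof.* The case $p=0$ is immediate. Otherwise extend the batch to an infinite i.i.d. sequence, and let $S+1$ be the second index with $\pi_i(x)=a$. Then
$$w_\beta(x,a)=\min\{\lceil S\rceil_2,M\}\le2S,\qquad \mathbf P(S=k)=kp^2(1-p)^{k-1}.$$
This proves part 1.

Write $S=W+W'-1$, where $W,W'$ are independent geometric variables on $\{1,2,\dots\}$ with parameter $p$. Part 2 follows from $\mathbf ES\le2/p$.

Since $\mathbf P(W-1>y)\le e^{-py}$, we can couple these variables with standard exponentials so that $p(W-1)\le U$ and $p(W'-1)\le U'$. Then $p\,w_\beta(x,a)\le2+2U+2U'$. Part 3 follows from $\mathbf E(U-s)_+=e^{-s}$. ∎

### 4.2 The Perturbed-Leader Algorithm

---

**Algorithm 1: Perturbed Leader With Adaptive Poisson Noise**

**Input:** $A,T,d,\sigma$, a sampler for $\mathcal D$, and the oracle $\mathsf O$.

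Start with the empty list $L_1$ and the rate $n_1$. For $t=1,\dots,T$, let $Q_t=Q(L_t,n_t)$ and do the following.

1. Draw $\pi\sim Q_t$. Observe $x_t$, play $a_t=\pi(x_t)$, and observe $\ell_t(a_t)$.
2. With probability $r$, make this a *refresh round*. Draw a batch $\beta_t$ of $M$ policies from $Q_t$ and store it. Set $n_{t+1}=n_t+b\,\kappa_{\beta_t}$ and $L_{t+1}=L_t$.
3. Otherwise make this a *data round*, and set $n_{t+1}=n_t$.
   - Draw policies from $Q_t$ until one of them chooses $a_t$ at $x_t$. Give up after $M/2$ draws.
   - If the $k$-th draw succeeds, put $w=\lceil k\rceil_2$. With probability $\ell_t(a_t)\cdot\frac kw\cdot\big(1-\frac wM\big)$, set $L_{t+1}=L_t+(x_t,a_t,w)$.
   - In all other cases set $L_{t+1}=L_t$.

Every draw from $Q_t$ uses a new, independent Poisson list.

---

Every $n_t$ is balanced and satisfies $n_t(x,a,w)\ge B/w$. Let $p_t(a|x)$ be the probability that $\pi\sim Q_t$ chooses $a$ at $x$. Let $q_t(x,a,\cdot)$ be the law in Proposition 2 for $p=p_t(a|x)$.

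Condition on the past, on $(x_t,\ell_t)$, and on round $t$ being a data round. With $p=p_t(a|x_t)$, the probability of playing $a$ and succeeding at draw $k\le M/2$ is $p^2(1-p)^{k-1}$. Proposition 2(1) therefore gives
$$\mathbf P\big((x_t,a,w)\text{ is stored}\big)=\frac{\ell_t(a)}{w}\Big(1-\frac wM\Big)q_t(x_t,a,w).\tag{2}$$
Both sides vanish when $w=M$. The same law $q_t$ thus governs the real records and the new artificial ones. This is why batch weights use the second match rather than the first.

We next count oracle calls. Step 1 makes one. Step 2 makes $rM\le2\sqrt A$ in expectation. Step 3 makes at most $\sum_ap_t(a|x_t)/p_t(a|x_t)\le A$ in expectation, where the sum is over actions of positive probability. The total is at most $1+2\sqrt A+A\le3A$. By Proposition 1, the remaining expected work is polynomial in $A$, $T$ and $1/\sigma$.

## 5 Regret Analysis

We first compare the learner's loss with the growth of the potential. We then relate the potential to the true losses and bound the error terms. The main theorems combine these steps.

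### 5.1 Potential Analysis

Let $\Phi_t=\Phi(L_t,n_t)$. Write
$$\Phi_{t+1}-\Phi_t=G_t-C_t,$$
where $G_t=0$ in refresh rounds and $C_t=0$ in data rounds.

Fix $\delta\in(0,1)$, and put $\iota=\log(5T/\delta)$ and $u=10\iota$. Then $\iota\ge2$, and (1) gives $J\le\log_2(4T)\le2\iota$. In a refresh round, write $w_t=w_{\beta_t}$ and define
$$y_t=\mathbf E_x\sum_a\frac{b}{n_t(x,a,w_t(x,a))},\qquad \zeta_t=\mathbf E_x\sum_a\big(w_t(x,a)\,p_t(a|x)-u\big)_+ .$$
In a data round, set $y_t=\zeta_t=0$. The number $y_t$ is the relative size of the new noise, and $\zeta_t$ measures how far the batch overestimates the inverse probabilities.

**Proposition 3 (Potential Bound).** *Algorithm 1 satisfies the following.*

*(a) $\Phi_1\ge-\sqrt{2dBJ}$ and $\Phi_{T+1}\le\phi(L_{T+1})$.*

*(b) $G_t\ge0$, $\ \mathbf E_tG_t^2\le8$, and*
$$\mathbf E_t[\ell_t(a_t)-G_t]\le r+\frac{4A}M+\sqrt{\frac{8d\,\mathbf E_ty_t}{\sigma}} .$$

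*(c) $C_t\le\sqrt{8db\,(u\,y_t+\zeta_t)}$.*

Records can have weight of order $M$, yet neither square root in (b) and (c) contains a factor of $M$. The proof is in Section 7.

### 5.2 From Potential To Regret

The stored records do not overstate the loss of any policy by much.

**Proposition 4.** *With probability at least $1-e^{-\iota}$,*
$$\phi(L_{T+1})\le\min_{\pi\in\Pi}\sum_{t=1}^T\ell_t(\pi(x_t))+M(d+\iota).$$

*Proof.* Fix $\pi$. Let $c_t=L_{t+1}(\pi)-L_t(\pi)$ and $a=\pi(x_t)$. For $y\in[0,1]$ we have $(1-y)(e^y-1)\le y$. Given the past and $(x_t,\ell_t)$, equation (2) yields
$$\mathbf E\,e^{c_t/M}\le1+\sum_w\frac{\ell_t(a)}w\Big(1-\frac wM\Big)\big(e^{w/M}-1\big)\,q_t(x_t,a,w)\le1+\frac{\ell_t(a)}M\le e^{\ell_t(a)/M}.$$
Hence $\exp\big(\frac1M\sum_t(c_t-\ell_t(\pi(x_t)))\big)$ has mean at most one. Apply Markov's inequality and a union bound over $\Pi$. ∎

We will use a standard one-sided martingale inequality twice. Let $X_t\ge0$ be bounded and determined by the end of round $t$, and fix $\lambda>0$. With probability at least $1-e^{-\iota}$,
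$$\sum_t\mathbf E_tX_t\le\sum_tX_t+\frac\lambda2\sum_t\mathbf E_tX_t^2+\frac\iota\lambda .\tag{3}$$
Indeed, $\mathbf E_te^{-\lambda X_t}\le\exp(-\lambda\mathbf E_tX_t+\frac{\lambda^2}2\mathbf E_tX_t^2)$, and Markov's inequality applies to the resulting supermartingale.

**Proposition 5.** *Suppose $\iota\le b$. With probability at least $1-3e^{-\iota}$,*
$$\sum_t\mathbf E_ty_t\le10A\iota^2\qquad\text{and}\qquad\sum_tC_t\le32\sqrt{ATd\iota^3/\sigma}.$$

*Proof.* By (1), $b/n_t\le bM/B\le1$ everywhere. It follows that $y_t\le A$ and $n_{T+1}\le(1+T)n_1$. Since $y\le2\log(1+y)$ on $[0,1]$, every run satisfies
$$\sum_ty_t\le2\,\mathbf E_x\sum_{a,w}\sum_t\log\frac{n_{t+1}(x,a,w)}{n_t(x,a,w)}\le2AJ\log(1+T)\le4A\iota^2 .$$
Apply (3) to $y_t$ with $\lambda=1/A$, using $y_t^2\le Ay_t$. This gives $\sum_t\mathbf E_ty_t\le8A\iota^2+2A\iota\le10A\iota^2$.

Let $K$ be the number of refresh rounds. Then $\mathbf Ee^K\le e^{(e-1)rT}\le e^{2b}$. So $K\le2b+\iota\le3b$ with probability at least $1-e^{-\iota}$.

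Since $u\ge2+8\iota$, Proposition 2(3) with $s=2\iota$ gives $\mathbf E\sum_t\zeta_t\le4ATe^{-2\iota}\le Ae^{-\iota}$. So $\sum_t\zeta_t\le A$ with probability at least $1-e^{-\iota}$.

On these events, Proposition 3(c) and the Cauchy–Schwarz inequality give
$$\sum_tC_t\le\sqrt{K\cdot8db\,(40A\iota^3+A)}\le\sqrt{984\,b^2Ad\iota^3}.$$
Finally, $b^2=T/\sigma$ and $\sqrt{984}<32$. ∎

### 5.3 Regret and Oracle Complexity of Algorithm 1

Our first theorem contains Main Results 1 and 2.

**Theorem 1 (Square-Root Regret).** *Let $\Pi$ be finite and $\sigma\in(0,1]$. Algorithm 1 makes at most $3A$ oracle calls per round in expectation, and its expected run time is polynomial in $A$, $T$ and $1/\sigma$. For every adversary and every $\delta\in(0,1)$, with probability at least $1-\delta$,*
$$\mathrm{Reg}\le60\sqrt{\frac{ATd}{\sigma}}\;\log^{3/2}\frac{5T}\delta .$$

*Proof.* The computational claims were shown in Section 4.2. Let $R=\sqrt{ATd\iota^3/\sigma}$. If $\iota>b$, then $R\ge b^2\ge T$ and there is nothing to prove. So assume $\iota\le b$.

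Let $X_t=G_t+1-\ell_t(a_t)$. By Proposition 3(b), $X_t\ge0$ and $\mathbf E_tX_t^2\le(\sqrt8+1)^2\le15$. Inequality (3) with $\lambda=\sqrt{2\iota/(15T)}$ gives
$$\sum_t(\ell_t(a_t)-G_t)\le\sum_t\mathbf E_t[\ell_t(a_t)-G_t]+\sqrt{30T\iota}.$$
This event and those of Propositions 4 and 5 hold together with probability at least $1-5e^{-\iota}\ge1-\delta$. We work on their intersection.

Proposition 3(b), Proposition 5 and the Cauchy–Schwarz inequality give
$$\sum_t(\ell_t(a_t)-G_t)\le rT+\frac{4AT}M+\sqrt{\frac{80\,ATd\iota^2}\sigma}+\sqrt{30T\iota}\le(1+4+9+6)R .$$
Next, $\sum_tG_t=\Phi_{T+1}-\Phi_1+\sum_tC_t$. By Propositions 3(a), 4 and 5,
$$\sum_tG_t\le\min_{\pi\in\Pi}\sum_t\ell_t(\pi(x_t))+M(d+\iota)+\sqrt{2dBJ}+32R .$$
Here $M(d+\iota)\le2\sqrt{\sigma AT/d}\cdot2d\iota\le4R$, and $\sqrt{2dBJ}=2J\sqrt{ATd/\sigma}\le4R$. Adding the last two displays gives $\mathrm{Reg}\le60R$. ∎

The algorithm does not depend on $\delta$, so taking $\delta=1/T$ also bounds the expected regret. The lower bound in Table 1 uses a known uniform distribution on about $d/\log A$ contexts. It therefore applies to learners that can sample $\mathcal D$.

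For infinite classes we use Natarajan's lemma [21, Lemma 29.4]: a class of Natarajan dimension $d_0$ has at most $(kA^2)^{d_0}$ distinct restrictions to any $k$ contexts.

**Theorem 2 (Infinite Policy Classes).** *Let $\sigma=1$, and let $\Pi$ be countable with Natarajan dimension $d_0\ge1$. Set*
$$k_0=\lceil28T^6/\delta\rceil,\qquad k=\lceil k_0^2/\delta\rceil,\qquad d=d_0\log(kA^2).$$
*With this value of $d$, the regret bound of Theorem 1 holds with probability at least $1-3\delta$. In particular, $\mathrm{Reg}=O(\sqrt{ATd_0}\,\log^2(T/\delta))$.*

*Proof.* We may assume $T\ge Ad$. Then $A\le T$, $b\le T$, $M\le2T$ and $B\le4T^3$. The algorithm makes at most $T(1+M)\le3T^2$ draws of a policy. By Proposition 1, each draw uses at most $9T^4$ contexts in expectation. Including the $T$ real contexts, the expected total is at most $28T^6$. So the run uses at most $k_0$ contexts with probability at least $1-\delta$.

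Now draw a pool of $k$ i.i.d. contexts from $\mathcal D$. Consider a second run, with the same rule for choosing losses, in which every real and artificial context is drawn uniformly from the pool. Given the pool, this is an instance with i.i.d. contexts and at most $e^d$ distinct policies. Theorem 1 applies to it.

With probability at least $1-k_0^2/k\ge1-\delta$, the first $k_0$ indices drawn from the pool are distinct. Given that event, the corresponding contexts are i.i.d. from $\mathcal D$. The two runs can therefore be coupled to coincide with probability at least $1-2\delta$. ∎

## 6 Remarks

The proof uses the sign of the perturbation in one essential place, the moment bound (5) below. If artificial gains were allowed, a rare gain of weight $M$ could decide which policy the oracle returns, and second moments alone would no longer control the oracle's advantage. The shift that makes all increments nonpositive in [24] serves the same purpose.

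Our result has three limitations.

- Like [19, 23, 5], we need unlabeled samples from $\mathcal D$. We do not obtain $\sqrt T$ regret when the only available contexts are those seen during play.
- Our oracle returns a minimizing policy, as in [9, 3, 22]. The relaxation methods [19, 23, 5] need only the minimum value.
- Relaxation methods also handle an arbitrary context sequence that is known in advance. Our analysis does not cover that case.

We make no claim that the logarithmic factors or the dependence on $\sigma$ are optimal.

## 7 Proof of Proposition 3

### 7.1 Technical Lemmas

In sums over $(a,w)$, rates are evaluated at $(x,a,w)$ and action probabilities at $(a|x)$.

**Lemma 1.** *Let $L$ be a list, and let $g$ and $n$ be rates with $n$ bounded away from zero. Let $P\sim\mathrm{Poi}(n)$, $\hat\pi=\mathsf O(L+P)$ and $p(a|x)=\mathbf P(\hat\pi(x)=a)$. Then*
$$\int g(z)\,\mathbf E\big[z(\mathsf O(L+P+z))\big]\,m(dz)\ \ge\ \mathbf E_x\sum_{a,w}g\,p-\sqrt{2d\;\mathbf E_x\sum_{a,w}\frac{g^2\,w\,p}{n}} .\tag{4}$$

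*Proof.* For each policy $\pi$, define
$$Z_\pi=\sum_{z\in P}\frac{g(z)}{n(z)}\,z(\pi),\qquad \mu_\pi=\int g(z)\,z(\pi)\,m(dz),\qquad V_\pi=\int\frac{g(z)^2}{n(z)}\,z(\pi)^2\,m(dz).$$
By (P3), the left side of (4) equals $\mathbf EZ_{\hat\pi}$.

Let $\lambda>0$. Every summand of $Z_\pi$ is nonnegative, and $e^{-y}-1+y\le y^2/2$ for $y\ge0$. Hence (P2) gives
$$\mathbf E\,e^{\lambda(\mu_\pi-Z_\pi)}=\exp\int\Big(e^{-\lambda g\,z(\pi)/n}-1+\frac{\lambda g\,z(\pi)}n\Big)\,n\,dm\ \le\ e^{\lambda^2V_\pi/2}.\tag{5}$$
By Jensen's inequality and (5),
$$\mathbf E\Big[\lambda(\mu_{\hat\pi}-Z_{\hat\pi})-\frac{\lambda^2}2V_{\hat\pi}\Big]\le\log\sum_{\pi\in\Pi}\mathbf E\,e^{\lambda(\mu_\pi-Z_\pi)-\lambda^2V_\pi/2}\le d .$$
Optimizing over $\lambda$ gives $\mathbf EZ_{\hat\pi}\ge\mathbf E\mu_{\hat\pi}-\sqrt{2d\,\mathbf EV_{\hat\pi}}$.

For a fixed record $z=(x,a,w)$, we have $\mathbf E\,z(\hat\pi)=w\,p(a|x)$ and $\mathbf E\,z(\hat\pi)^2=w^2p(a|x)$. By Fubini's theorem and the definition of $m$,
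$$\mathbf E\mu_{\hat\pi}=\mathbf E_x\sum_{a,w}g\,p,\qquad\mathbf EV_{\hat\pi}=\mathbf E_x\sum_{a,w}\frac{g^2wp}n .$$
This proves (4). ∎

For any two lists $F$ and $F'$, the definition of a minimizer gives
$$F'\big(\mathsf O(F+F')\big)\ \le\ \phi(F+F')-\phi(F)\ \le\ F'\big(\mathsf O(F)\big).\tag{6}$$
Together with Lemma 1, this bounds the cost of adding noise.

**Lemma 2.** *Let $n$ and $g$ be balanced rates, with $n'=n+g$ bounded away from zero. Let $p'$ denote the action probabilities of $Q(L,n')$. Then*
$$\Phi(L,n)-\Phi(L,n')\le\sqrt{2d\;\mathbf E_x\sum_{a,w}\frac{g^2\,w\,p'}{n'}} .$$

*Proof.* Take independent $P\sim\mathrm{Poi}(n)$ and $P^+\sim\mathrm{Poi}(g)$. By (P1), $P'=P+P^+$ has law $\mathrm{Poi}(n')$. Use (6), and then apply (P3) to $P^+$ given $P$:
$$\mathbf E\phi(L+P')-\mathbf E\phi(L+P)\ge\mathbf E\sum_{z\in P^+}z\big(\mathsf O(L+P')\big)=\int g(z)\,\mathbf E\big[z(\mathsf O(L+P'+z))\big]\,m(dz).$$
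Now apply Lemma 1 with rate $n'$. Since $g$ is balanced, the first term on the right of (4) is $\mathbf E_x\sum_ap'\sum_wg=\bar g=\bar n'-\bar n$. Rearranging gives the claim. ∎

Lemma 2 involves the action probabilities after a refresh, while the batch was drawn before it. The next lemma compares the two.

**Lemma 3.** *If $t$ is a refresh round, then for all $x$, $a$ and $w\in\mathcal W$,*
$$w\,p_{t+1}(a|x)\le4\max\{1,\ w\,p_t(a|x)\}.$$

*Proof.* Fix the batch, and let $f=b\kappa_{\beta_t}/n_t$, so that $n_{t+1}=(1+f)n_t$. From $n_t\ge B/w$ and (1),
$$0\le f\le\frac{bM}B\le\frac1J,\qquad \int f^2n_t\,dm=\mathbf E_x\sum_{a,w}\frac{b^2\kappa_{\beta_t}}{w\,n_t}\le\frac{Ab^2}B=\frac1{2J}.$$
Let $\rho$ be the density in (P4), and take expectations under $\mathrm{Poi}(n_t)$. Because $Jf\le1$, we have $(1+f)^J\le e^{Jf}\le1+Jf+J^2f^2$. By (P2),
$$\mathbf E\rho^J=\exp\int\big((1+f)^J-1-Jf\big)\,n_t\,dm\le e^{J/2}.$$
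Since $L_{t+1}=L_t$, Hölder's inequality gives
$$p_{t+1}(a|x)=\mathbf E\big[\rho\,\mathbf 1\{\mathsf O(L_t+P)(x)=a\}\big]\le e^{1/2}\,p_t(a|x)^{1-1/J}.$$
Multiply by $w$ and use $w^{1/J}\le2$. We obtain $w\,p_{t+1}\le2e^{1/2}(w\,p_t)^{1-1/J}\le4\max\{1,w\,p_t\}$. ∎

### 7.2 Proof of Proposition 3

**(a)** Apply Lemma 2 to the empty list, with $n=0$ and $g=n_1$. The potential at rate zero is zero. Since $n_1w=B$,
$$-\Phi_1\le\sqrt{2d\,\mathbf E_x\sum_{a,w}B\,p_1}=\sqrt{2dBJ}.$$
For the second inequality, let $\pi=\mathsf O(L_{T+1})$ and $P\sim\mathrm{Poi}(n_{T+1})$. Then
$$\Phi_{T+1}\le L_{T+1}(\pi)+\mathbf EP(\pi)-\bar n_{T+1}=\phi(L_{T+1}).$$

**(b)** If no record is stored, then $G_t=0$. If $z=(x,a,w)$ is stored, then (6) with $P\sim\mathrm{Poi}(n_t)$ gives
$$0\le\mathbf E_P\big[z(\mathsf O(L_t+P+z))\big]\le G_t\le w\,p_t(a|x).\tag{7}$$
Given $x_t$ and $a_t$, the untruncated waiting time $W$ in Step 3 is geometric with parameter $p=p_t(a_t|x_t)$. A stored record has $w\le2W$, and $\mathbf EW^2\le2/p^2$. Hence $\mathbf E_tG_t^2\le8$.

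Condition on the past. Let $h\le1/\sigma$ be the density of $x_t$, and let $\bar\ell(x,a)$ be the mean of $\ell_t(a)$ given $x_t=x$. By (2), the record stored in a data round has the sub-probability law $g\,dm$, where
$$g(x,a,w)=h(x)\,\bar\ell(x,a)\Big(1-\frac wM\Big)q_t(x,a,w).$$
By (7), the mean of $G_t$ in a data round is at least the left side of (4), with $L=L_t$ and $n=n_t$. We estimate the two terms on the right of (4).

By Proposition 2(2) and $\mathbf E_xh=1$,
$$\mathbf E_x\sum_{a,w}g\,p_t\ \ge\ \mathbf E_x\Big[h\sum_a\bar\ell\,p_t\Big]-\frac1M\,\mathbf E_x\Big[h\sum_{a,w}q_t\,w\,p_t\Big]\ \ge\ \mathbf E_t\ell_t(a_t)-\frac{4A}M .$$
The same proposition gives $q_t\,w\,p_t\le4$ pointwise. Also $g\le q_t/\sigma$, and the definition of $y_t$ gives $\mathbf E_ty_t=rb\,\mathbf E_x\sum_{a,w}q_t/n_t$. Therefore
$$\mathbf E_x\sum_{a,w}\frac{g^2\,w\,p_t}{n_t}\le\frac4{\sigma^2}\,\mathbf E_x\sum_{a,w}\frac{q_t}{n_t}=\frac{4\,\mathbf E_ty_t}{\sigma^2rb}=\frac{4\,\mathbf E_ty_t}\sigma .$$
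A data round has probability $1-r$, so
$$\mathbf E_tG_t\ge(1-r)\Big(\mathbf E_t\ell_t(a_t)-\frac{4A}M-\sqrt{\frac{8d\,\mathbf E_ty_t}\sigma}\Big).$$
Since $\mathbf E_t\ell_t(a_t)\le1$, part (b) follows.

**(c)** The claim is trivial in a data round. In a refresh round, apply Lemma 2 with $g=b\kappa_{\beta_t}$, and then Lemma 3:
$$C_t\le\sqrt{8db\;\mathbf E_x\sum_a\frac{b}{n_{t+1}(x,a,w_t(x,a))}\,\max\{1,\ w_t(x,a)\,p_t(a|x)\}} .$$
We have $\max\{1,v\}\le u+(v-u)_+$ for all $v$, and $b/n_{t+1}\le b/n_t\le1$. The expectation under the root is therefore at most $u\,y_t+\zeta_t$. ∎

## References

1. J. Abernethy, C. Lee, A. Sinha, A. Tewari. Online linear optimization via smoothing. *COLT*, 2014.
2. A. Agarwal, M. Dudík, S. Kale, J. Langford, R. Schapire. Contextual bandit learning with predictable rewards. *AISTATS*, 2012.
3. A. Agarwal, D. Hsu, S. Kale, J. Langford, L. Li, R. Schapire. Taming the monster: a fast and simple algorithm for contextual bandits. *ICML*, 2014.
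4. P. Auer, N. Cesa-Bianchi, Y. Freund, R. Schapire. The nonstochastic multiarmed bandit problem. *SIAM J. Comput.*, 2002.
5. K. Banihashem, M. Hajiaghayi, S. Shin, M. Springer. An improved relaxation for oracle-efficient adversarial contextual bandits. *NeurIPS*, 2023.
6. A. Block, Y. Dagan, N. Golowich, A. Rakhlin. Smoothed online learning is as easy as statistical learning. *COLT*, 2022.
7. L. Devroye, G. Lugosi, G. Neu. Prediction by random-walk perturbation. *COLT*, 2013.
8. J. Duchi, E. Hazan, Y. Singer. Adaptive subgradient methods for online learning and stochastic optimization. *JMLR*, 2011.
9. M. Dudík, D. Hsu, S. Kale, N. Karampatziakis, J. Langford, L. Reyzin, T. Zhang. Efficient optimal learning for contextual bandits. *UAI*, 2011.
10. N. Haghtalab, Y. Han, A. Shetty, K. Yang. Oracle-efficient online learning for smoothed adversaries. *NeurIPS*, 2022.
11. E. Hazan, T. Koren. The computational power of optimization in online learning. *STOC*, 2016.
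12. A. Kalai, S. Vempala. Efficient algorithms for online decision problems. *J. Comput. Syst. Sci.*, 2005.
13. A. Kulkarni, K. Nguyen, W. Chang, Y. Dai. Introducing feedback delays to non-delayed adversarial MDPs: optimal $\sqrt S$ and $\sqrt K$ dependencies in tabular and linear AMDPs. arXiv:2611.17214, 2026.
14. G. Last, M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.
15. M. Li, T. Tsuchiya. Minimax optimal regret bound for adversarial MDPs with unknown transitions. arXiv:2611.36511, 2026.
16. H. Liu, C.-Y. Wei, H. Zhou. A computationally efficient and rate-optimal algorithm for adversarial linear MDPs with (aggregate) bandit feedback. arXiv:2610.30801, 2026.
17. G. Neu. Explore no more: improved high-probability regret bounds for non-stochastic bandits. *NeurIPS*, 2015.
18. G. Neu, G. Bartók. Importance weighting without importance weights: an efficient algorithm for combinatorial semi-bandits. *JMLR*, 2016.
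19. A. Rakhlin, K. Sridharan. BISTRO: an efficient relaxation-based method for contextual bandits. *ICML*, 2016.
20. D. Russo, J. Zou. Controlling bias in adaptive data analysis using information theory. *AISTATS*, 2016.
21. S. Shalev-Shwartz, S. Ben-David. *Understanding Machine Learning*. Cambridge University Press, 2014.
22. V. Syrgkanis, A. Krishnamurthy, R. Schapire. Efficient algorithms for adversarial contextual learning. *ICML*, 2016.
23. V. Syrgkanis, H. Luo, A. Krishnamurthy, R. Schapire. Improved regret bounds for oracle-based adversarial contextual bandits. *NeurIPS*, 2016.
24. M. Wang. Randomized linear programming solves the discounted Markov decision problem in nearly-linear (sometimes sublinear) run time. arXiv:1704.01869, 2017.
25. C. Wu, J. Sima, W. Szpankowski. Oracle-efficient hybrid online learning with unknown distribution. *COLT*, 2024.
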